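\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\CP}{\mathbf{C}P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Comparison of all Laplace eigenvalues on K\"ahler manifolds:
factorisation method in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The factorisation chain for magnetic Schr\"odinger operators on curved surfaces is
extended to K\"ahler manifolds of any dimension. It is used to prove that if the
bisectional curvature of a compact K\"ahler manifold is at least that of $\CP^n$, then
each of its Laplace eigenvalues is at least the corresponding eigenvalue of $\CP^n$.
Equality for a single positive eigenvalue characterises the Fubini--Study metric.
We also obtain the comparison in a magnetic field, the opposite inequality under an
upper curvature bound, and the comparison of regular Sasakian manifolds of sectional
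curvature at least $1$ with the round sphere.
\end{abstract}

\section{Introduction}

Sharp lower bounds for the first eigenvalue of the Laplace--Beltrami operator in terms
of curvature go back to Lichnerowicz \cite{Lich}, but much less is known about the rest
of the spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ The {\it eigenvalue
comparison problem} asks whether a manifold which is more curved than a model space has
all its eigenvalues at least as large as those of the model.

Colding and Minicozzi \cite{CM} raised this question for the round sphere and Ricci
curvature, in connection with Yau's problem on the number of harmonic functions of
polynomial growth. Donnelly \cite{Don} showed that a Ricci bound is not enough.
E.~Milman \cite{Mil} proved the comparison for uniformly log-concave measures on
Euclidean space, using Caffarelli's contraction theorem. Recently Lin, Wang and Xu
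\cite{LWX} solved the problem in dimension two: on $S^2$ with Gaussian curvature
$K\ge1$ every eigenvalue is at least that of the unit sphere, and equality for a
positive eigenvalue forces the metric to be round. A version for the Dirac operator was
found by Qiu, Shi and Wu \cite{QSW}.

In this paper we solve the problem for K\"ahler manifolds of every complex dimension
$n$. The model is $\CP^n$ with the Fubini--Study metric of holomorphic sectional
curvature $4$. The hypothesis is the usual bound on the bisectional curvature,
\begin{equation}
R(X,\bar X,Y,\bar Y)\ \ge\ |X|^2|Y|^2+|\la X,Y\ra|^2 ,
\label{bis}
\end{equation}
which is an equality for the model. Under this hypothesis Li and Wang \cite{LW} proved
the comparison of volume and diameter, and Datar and Seshadri \cite{DS} the rigidity of
the diameter. The K\"ahler version of Lichnerowicz's estimate covers the first $n(n+2)$
positive eigenvalues (see \cite{CWZ} for the related rigidity). Volume comparison and
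Weyl's law cover the eigenvalues beyond some index depending on the metric. For $n\ge2$
we know of no earlier sharp bound in between. We prove that
$$
\lambda_k(M)\ \ge\ \lambda_k(\CP^n)\qquad\mbox{for all } k,
$$
and that equality for one $k\ge1$ is possible only for the model itself (Theorem 4).

We use the factorisation method in the form developed by Ferapontov and Veselov
\cite{FV}. On a surface the transformation
$$
L=D^*D\ \to\ \tilde L=DD^*
$$
preserves the positive spectrum and adds the Gaussian curvature to the magnetic field.
The ground states which it removes are holomorphic sections, so they can be counted.
When the curvature is constant, $\tilde L$ can be factorised again after a shift, and
the resulting chain gives the whole spectrum. The proof in \cite{LWX} rests on the fact
that a curvature bound turns this chain into a chain of inequalities.

For $n\ge2$ there is an obstacle. The derivative of a symmetric tensor has a
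non-symmetric part, which enters the commutation relation with the wrong sign. In
section 2 we remove the obstacle by including this part in the factorised operators with
a large weight (Theorem 1). This is the main new step.

In section 3 we count the ground states along the chain and estimate all the levels of a
magnetic Schr\"odinger operator from below and from above. Section 4 treats the
Laplace--Beltrami operator and the case of equality.

In the last section we apply the magnetic estimates to circle bundles. This gives the
inequality asked for in \cite{CM} on regular Sasakian manifolds of sectional curvature
at least $1$. We do not settle the question for general Riemannian manifolds of
sectional curvature at least $1$.

\section{Factorisation chain on a K\"ahler manifold: local theory}

Let $M$ be a compact connected K\"ahler manifold of complex dimension $n$. We write its
metric and Laplace--Beltrami operator as
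$$
ds^2=\sum g_{i\bar j}\,dz^id\bar z^j,\qquad
\Delta=4\sum g^{i\bar j}\partial_i\partial_{\bar j}.
$$
For the Fubini--Study metric $g_{i\bar j}=\partial_i\partial_{\bar j}\ln(1+|z|^2)$.
Let $T$ be the holomorphic tangent bundle with the Hermitian metric $g_{i\bar j}$, and
let $\xi$ be a holomorphic Hermitian line bundle. All bundles carry their Chern
connections. From now on indices refer to a unitary frame $e_1,\dots,e_n$ of $T$, and
repeated derivatives are covariant.

The {\it magnetic field} $B$ and the curvature tensor $R$ are defined by
$$
[\nabla_i,\nabla_{\bar j}]=B_{i\bar j}\quad\mbox{on }\xi,\qquad
[\nabla_i,\nabla_{\bar j}]\,e_k=\sum_l R_{i\bar jk\bar l}\,e_l .
$$
The tensor $R$ is symmetric in $i,k$ and in $\bar j,\bar l$, and the Ricci tensor is
$R_{i\bar j}=\sum_kR_{i\bar jk\bar k}$. We put
$R(X,\bar X,Y,\bar Y)=\sum R_{i\bar jk\bar l}X_i\bar X_jY_k\bar Y_l$. The curvature of
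the Fubini--Study metric is
$R^0_{i\bar jk\bar l}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$.

Fix constants $\kappa\ge0$ and $\beta$ with $(n+1)\kappa+\beta>0$, and set
$$
R'=R-\kappa R^0,\qquad B'_{i\bar j}=B_{i\bar j}-\beta\delta_{ij},\qquad
a_m=(n+1+2m)\kappa+\beta .
$$
Our main assumption is
\begin{equation}
R'(X,\bar X,Y,\bar Y)\ge0\quad\mbox{for all }X,Y\in T,\qquad B'\ge0 .
\label{ass}
\end{equation}

The chain will act on the bundles
$$
E_m=S^mT\otimes\xi\ \subset\ T^{\otimes m}\otimes\xi,\qquad m=0,1,2,\dots,
$$
with the norms induced from the tensor powers. For a tensor field $s$ with values in
$\xi$ define
$$
Ds=\sum_i e_i\otimes\nabla_{\bar i}\,s .
$$
This is the operator $\bar\partial$ with its index raised, so its kernel consists of the
holomorphic sections. Its adjoint sends $\tau=\sum e_i\otimes\tau_i$ to
$D^*\tau=-\sum\nabla_i\tau_i$.

Let $P$ denote the interchange of the first two factors $T$ in a tensor product. Since
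the curvature has type $(1,1)$, the derivatives $\nabla_{\bar i}$ commute:
\begin{equation}
P\,DDs=DDs .
\label{comm}
\end{equation}
This property of $D$ is well known, see e.g.\ \cite{EP}.

Every $\tau\in T\otimes E_m$ has an orthogonal decomposition $\tau=\tau^++\tau^-$, where
$\tau^+\in E_{m+1}$ is the complete symmetrisation of $\tau$. The decomposition is
parallel, and we write $D=D^++D^-$ accordingly. For $m=0$ we have $\tau^-=0$. For
$m\ge1$ the tensor $\tau^+$ is the average of $\tau$ and of the $m$ tensors obtained by
interchanging its first index with one of the others. Hence
$(m+1)|\tau^+|^2=|\tau|^2+m\la P\tau,\tau\ra$, that is,
\begin{equation}
\la P\tau,\tau\ra=|\tau^+|^2-\frac1m\,|\tau^-|^2 .
\label{swap}
\end{equation}

For a section $\tau$ of $T\otimes E_m$ we have
$\|D^*\tau\|^2=-\int\sum\la\nabla_{\bar j}\nabla_i\tau_i,\tau_j\ra$. Commuting the two
derivatives and integrating by parts, we obtain the Bochner--Kodaira formula
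\begin{equation}
\|D^*\tau\|^2=\int_M\la PD\tau,D\tau\ra+\int_M\Theta(\tau),
\label{BK}
\end{equation}
where
\begin{equation}
\Theta(\tau)=\sum(B_{i\bar j}+R_{i\bar j})\la\tau_i,\tau_j\ra
+m\sum R_{i\bar jk\bar l}\,\tau_{ikA}\,\overline{\tau_{jlA}} .
\label{Theta}
\end{equation}
Here $A$ stands for the remaining $m-1$ indices, and the last sum is absent for $m=0$.

Consider first the curvature term. Let $\Theta'$ be the expression (\ref{Theta}) formed
from $R'$ and $B'$ instead of $R$ and $B$. The contribution of $\kappa R^0$ and
$\beta\delta_{ij}$ is $((n+1+m)\kappa+\beta)|\tau|^2+m\kappa\la P\tau,\tau\ra$. So by
(\ref{swap})
\begin{equation}
\Theta(\tau)=a_m|\tau^+|^2+\big((n+m)\kappa+\beta\big)|\tau^-|^2+\Theta'(\tau).
\label{split}
\end{equation}
To find the sign of $\Theta'$, put
$$
X_i(\zeta)=\sum\tau_{ik_1\dots k_m}\bar\zeta_{k_1}\cdots\bar\zeta_{k_m},\qquad
\zeta\in\mathbf{C}^n ,
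$$
and denote by $\mathbf{E}$ the average with the Gaussian weight
$\pi^{-n}e^{-|\zeta|^2}$. Wick's formula gives
$$
\mathbf{E}\big(X_i\bar X_j\zeta_k\bar\zeta_l\big)=
m!\,\delta_{kl}\la\tau_i,\tau_j\ra+m\cdot m!\sum_A\tau_{ikA}\overline{\tau_{jlA}} .
$$
In the first term $\zeta_k$ is paired with $\bar\zeta_l$, and in the second with a
factor of $X_i$. Therefore
\begin{equation}
\Theta'(\tau)=\sum B'_{i\bar j}\la\tau_i,\tau_j\ra+
\frac1{m!}\,\mathbf{E}\,R'\big(X(\zeta),\overline{X(\zeta)},\zeta,\bar\zeta\big),
\label{gauss}
\end{equation}
and $\Theta'\ge0$ under the assumption (\ref{ass}). This is a form of the
Demailly--Skoda theorem \cite{DSk} for symmetric powers (cf.\ \cite{Ber}, \cite{LSY}).

Now consider the first term in (\ref{BK}). The direct analogue of the chain in \cite{FV}
would pass from $(D^+)^*D^+$ on $E_m$ to $D^+(D^+)^*$ on $E_{m+1}$. However, for a
section $t$ of $E_{m+1}$ the formulae (\ref{swap}) and (\ref{BK}) give
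$$
\|D^*t\|^2=\|D^+t\|^2-\frac1{m+1}\,\|D^-t\|^2+\int_M\Theta(t),
$$
and the negative term prevents a lower bound by the next operator of that chain.

Instead we choose a constant $\gamma\ge1$ and introduce on $E_m$ the factorised
operators
\begin{equation}
L_m=(D^++\sqrt\gamma\,D^-)^*(D^++\sqrt\gamma\,D^-)=D^*(D^++\gamma D^-).
\label{Lm}
\end{equation}
Their quadratic forms are
\begin{equation}
(L_ms,s)=\|D^+s\|^2+\gamma\|D^-s\|^2 .
\label{form}
\end{equation}
The first operator $L_0=D^*D$ does not depend on $\gamma$.

Take a smooth section $s$ of $E_m$ and put
$$
t=D^+s,\qquad \tau=t+\gamma D^-s,\qquad \sigma=DDs,\qquad x=Dt .
$$
Then $L_ms=D^*\tau$. Since symmetrisation is parallel, $x$ is the orthogonal projection
of $\sigma$ onto $T\otimes E_{m+1}$. In particular $x^+=D^+t$ is the complete
symmetrisation of $\sigma$. With $\sigma_1=\sigma-x^+$ we have
$$
D\tau=\gamma\sigma-(\gamma-1)x=x^++\gamma\sigma_1-(\gamma-1)x^- .
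$$
The tensor $x^+$ is fixed by $P$ and is orthogonal to $\sigma_1$ and $x^-$. From
(\ref{comm}), the projection property and (\ref{swap}) we get, respectively,
$$
P\sigma_1=\sigma_1,\qquad \la\sigma_1,x^-\ra=|x^-|^2,\qquad
\la Px^-,x^-\ra=-\frac{|x^-|^2}{m+1}.
$$
It follows that
\begin{equation}
\la PD\tau,D\tau\ra=|x^+|^2+\gamma^2|\sigma_1|^2-
\Big(2\gamma(\gamma-1)+\frac{(\gamma-1)^2}{m+1}\Big)|x^-|^2 .
\label{exp}
\end{equation}
The same three relations show that
$$
|x^-|^2=\Big\la\sigma_1,\frac{x^-+Px^-}{2}\Big\ra,\qquad
\Big|\frac{x^-+Px^-}{2}\Big|^2=\frac{m}{2m+2}\,|x^-|^2 .
$$
By the Cauchy--Schwarz inequality, $|x^-|^2\le\frac{m}{2m+2}|\sigma_1|^2$. For $m=0$
this means that $x^-=0$. For $m\ge1$ it means that the last two terms of (\ref{exp})
together are at least
$$
\Big(2\gamma+\frac{2\gamma^2}{m}-\frac{(\gamma-1)^2}{m+1}\Big)|x^-|^2\ \ge\
\gamma|x^-|^2 .
$$
In both cases we have at every point
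\begin{equation}
\la PD\tau,D\tau\ra\ \ge\ |D^+t|^2+\gamma|D^-t|^2 .
\label{point}
\end{equation}

The integral of the right-hand side is $(L_{m+1}t,t)$. We substitute (\ref{point}) and
(\ref{split}) into (\ref{BK}), using $\tau^+=t$, $\tau^-=\gamma D^-s$ and the inequality
$(n+m)\kappa+\beta\ge a_0$ for $m\ge1$. This proves

\begin{theorem}
Assume (\ref{ass}), and let $\gamma\ge1$, $m\ge0$. For every smooth section $s$ of
$E_m$, with $t=D^+s$ and $\tau=t+\gamma D^-s$,
\begin{equation}
\|L_ms\|^2\ \ge\ (L_{m+1}t,t)+a_m\|t\|^2+a_0\gamma^2\|D^-s\|^2+\int_M\Theta'(\tau),
\label{chain}
\end{equation}
and $\Theta'(\tau)\ge0$ at every point.
\end{theorem}

{\bf Remark.} For $n=1$ all tensors are symmetric and $D^-=0$. The operators $L_m$ are
then the factorised operators of \cite{FV} with magnetic fields $B+mK$ in the notation
of that paper. For trivial $\xi$, (\ref{chain}) becomes the ladder inequality of
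\cite{LWX}.

\section{Global geometry and bounds for the magnetic spectrum}

By (\ref{form}) we have $(L_ms,s)\ge\|Ds\|^2$, and the same inequality holds for the
principal symbols. Thus $L_m$ is a non-negative self-adjoint elliptic operator, with
discrete spectrum and smooth eigensections. Its kernel is the space of holomorphic
sections of $E_m$, of dimension
$$
h_m=\dim H^0(M,S^mT\otimes\xi).
$$
Let $N_m(\mu)$ be the number of eigenvalues of $L_m$ not exceeding $\mu$, counted with
multiplicity.

Let $\mu\ge0$ and suppose that $a_0\gamma>\mu$. Denote by $V$ the span of the
eigensections of $L_m$ with eigenvalues in $(0,\mu]$. For $s\in V$ we have
$\|L_ms\|^2\le\mu(L_ms,s)$. Together with (\ref{form}) and (\ref{chain}) this gives
\begin{equation}
(L_{m+1}t,t)+\gamma(a_0\gamma-\mu)\|D^-s\|^2+\int_M\Theta'(\tau)\ \le\
(\mu-a_m)\|t\|^2 .
\label{step}
\end{equation}
All three terms on the left are non-negative. For the second term this is the reason for
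taking $\gamma$ large.

If $t=0$, then (\ref{step}) gives $D^-s=0$. Hence $L_ms=0$, and so $s=0$. Thus
$s\mapsto t=D^+s$ is injective on $V$, and on its image
$(L_{m+1}t,t)\le(\mu-a_m)\|t\|^2$. Since $\dim V=N_m(\mu)-h_m$, the minimax principle
yields
\begin{equation}
N_m(\mu)\ \le\ h_m+N_{m+1}(\mu-a_m).
\label{count}
\end{equation}
For $\mu<0$ this inequality is trivial.

The total shift after $m$ steps is
$$
\nu_m=a_0+\dots+a_{m-1}=\kappa\,m(m+n)+\beta m .
$$
Fix $m\ge1$ and choose one $\gamma\ge1$ with $a_0\gamma>\nu_m$ for all the operators.
For $\mu<\nu_m$ we can apply (\ref{count}) $m$ times:
$$
N_0(\mu)\le h_0+\dots+h_{m-1}+N_m(\mu-\nu_m)=h_0+\dots+h_{m-1}.
$$
We have obtained the following result.

\begin{theorem}
Let $\mu_0\le\mu_1\le\dots$ be the eigenvalues of $L_0=D^*D$ on the sections of $\xi$.
Under the assumption (\ref{ass}), for every $m\ge1$,
$$
\mu_k\ \ge\ \kappa\,m(m+n)+\beta m\qquad\mbox{whenever}\quad k\ge h_0+\dots+h_{m-1}.
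$$
\end{theorem}

The magnetic Schr\"odinger operator on $\xi$ is
\begin{equation}
H=-2\sum_i(\nabla_i\nabla_{\bar i}+\nabla_{\bar i}\nabla_i)=4L_0+2\sum_iB_{i\bar i},
\label{H}
\end{equation}
so its $k$-th eigenvalue is at least $4\mu_k+2n\beta$.

For $\kappa>0$ the numbers $h_m$ are explicit. By the theorem of Mori \cite{Mori} and
Siu--Yau \cite{SY}, {\it a compact connected K\"ahler manifold with positive bisectional
curvature is biholomorphic to $\CP^n$}. Let $\xi={\cal O}(q)$ with $q\ge0$. The Euler
sequence $0\to{\cal O}\to{\cal O}(1)^{n+1}\to T\to0$ gives, for $m\ge1$, the exact
sequence
$$
0\to S^{m-1}\mathbf{C}^{n+1}\otimes{\cal O}(q+m-1)\to
S^m\mathbf{C}^{n+1}\otimes{\cal O}(q+m)\to E_m\to0 .
$$
The bundles ${\cal O}(j)$ with $j\ge0$ have no higher cohomology. Hence for all $m\ge0$
\begin{equation}
h_0+\dots+h_m=\binom{n+m}{n}\binom{n+m+q}{n},\qquad H^1(\CP^n,E_m)=0 .
\label{dim}
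\end{equation}

The vanishing of $H^1$ also allows us to run the chain backwards. Take any K\"ahler
metric on $\CP^n$ and any Hermitian metric on ${\cal O}(q)$, $q\ge0$, for which both
inequalities in (\ref{ass}) are reversed. Then $\Theta'\le0$ by (\ref{gauss}).

Let $\mu\ge0$, and let $U$ be a finite-dimensional space of smooth sections $t$ of
$E_{m+1}$ with
$$
D^-t=0,\qquad \|Dt\|^2\le\mu\|t\|^2 .
$$
The first condition implies $\nabla_{\bar j}t_i=\nabla_{\bar i}t_j$, so $t$ is a
$\bar\partial$-closed $(0,1)$-form with values in $E_m$. By (\ref{dim}) it is exact.
Therefore the space $\tilde U$ of smooth sections $s$ of $E_m$ with $Ds\in U$ has
dimension $\dim U+h_m$, and $D^-s=0$ on it.

For $s\in\tilde U$ and $t=Ds$, the formulae (\ref{BK}) and (\ref{split}) give
$\|D^*t\|^2\le(\mu+a_m)\|t\|^2$. Since $\|t\|^2=(s,D^*t)$, we conclude that
$$
\|Ds\|^2\le(\mu+a_m)\|s\|^2 .
$$
So $\tilde U$ has the same two properties as $U$, with $\mu+a_m$ in place of $\mu$.

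Starting from the holomorphic sections of $E_m$ and making $m$ such steps, we reach a
space of sections of $\xi$ of dimension $h_0+\dots+h_m$ on which
$\|Ds\|^2\le\nu_m\|s\|^2$. The minimax principle now gives

\begin{theorem}
Let $M=\CP^n$ with any K\"ahler metric and $\xi={\cal O}(q)$, $q\ge0$. If both
inequalities in (\ref{ass}) are reversed, then for every $m\ge0$
$$
\mu_k\ \le\ \kappa\,m(m+n)+\beta m\qquad\mbox{whenever}\quad
k<\binom{n+m}{n}\binom{n+m+q}{n}.
$$
\end{theorem}

{\bf Example 1. Magnetic monopole on $\CP^n$.}

For the Fubini--Study metric and the standard metric on ${\cal O}(q)$ we have $R'=0$ and
$B'=0$ with $\kappa=1$, $\beta=q$. Theorems 2 and 3 both apply. They show that the
spectrum of $L_0$ consists of the numbers $m(m+n+q)$ with multiplicities
$$
d(m,q)=\dim H^0(\CP^n,S^mT\otimes{\cal O}(q)),\qquad m=0,1,2,\dots
$$
This is the known spectrum of the monopole \cite{Kuw}. In particular, both theorems are
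sharp at every index $k$.

\section{Laplace--Beltrami operator and the case of equality}

Assume (\ref{bis}), and take for $\xi$ the trivial bundle with the constant metric. Then
$\kappa=1$, $\beta=0$ and $-\Delta=4L_0$. By Example 1, for $m\ge1$,
\begin{equation}
\lambda_k(\CP^n)=4m(m+n)\qquad\mbox{if}\quad
\binom{n+m-1}{n}^2\le k<\binom{n+m}{n}^2 .
\label{model}
\end{equation}
Theorem 2 and (\ref{dim}) therefore give $\lambda_k(M)\ge\lambda_k(\CP^n)$ for all $k$.

Suppose that equality holds for some $k\ge1$, and let $m$ be as in (\ref{model}). Then
$$
N_0(\nu_m)\ge k+1>h_0+\dots+h_{m-1}.
$$
Choose $\gamma\ge1$ with $a_0\gamma>\nu_m$. Applying (\ref{count}) $m-1$ times, we find
that $N_{m-1}(a_{m-1})>h_{m-1}$. So $L_{m-1}$ has an eigensection $s$ with eigenvalue in
$(0,a_{m-1}]$.

Apply (\ref{step}) to $s$, with $m-1$ in place of $m$ and $\mu=a_{m-1}$. The right-hand
side is zero, so all three terms on the left vanish. Consequently $\tau=t=Ds$ is a
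non-zero holomorphic section of $S^mT$, and $\Theta'(t)=0$ everywhere.

Consider the non-negative Hermitian form
$$
\rho_{i\bar j}=\sum_kR'_{i\bar jk\bar k}=R_{i\bar j}-(n+1)\delta_{ij}.
$$
We claim that it is degenerate wherever $t\ne0$. At such a point introduce the non-zero
polynomial $p=\sum t_{k_1\dots k_m}\bar\zeta_{k_1}\cdots\bar\zeta_{k_m}$. The vector
$X(\zeta)$ associated with $t$ in (\ref{gauss}) has the components
$X_i=\frac1m\,\partial p/\partial\bar\zeta_i$.

Since $\Theta'(t)=0$, the non-negative integrand in (\ref{gauss}) vanishes for every
$\zeta$. For fixed $\zeta$ the Hermitian form $Y\mapsto R'(Y,\bar Y,\zeta,\bar\zeta)$ is
non-negative, so $X(\zeta)$ lies in its kernel:
$$
\sum_{i,k,l}R'_{i\bar jk\bar l}\,X_i(\zeta)\,\zeta_k\bar\zeta_l=0,\qquad j=1,\dots,n .
$$
Now apply $\partial/\partial\zeta_j$ and sum over $j$. As $X$ depends only on
$\bar\zeta$, the symmetry of $R'$ gives $\sum\rho_{i\bar l}X_i\bar\zeta_l=0$. In a frame
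where $\rho$ is diagonal, with entries $r_i\ge0$, this reads
$$
\sum_i r_i\,\bar\zeta_i\,\frac{\partial p}{\partial\bar\zeta_i}=0 .
$$
If all the $r_i$ were positive, the operator on the left would multiply every monomial
of degree $m$ by a positive number, and $p$ would be zero. This proves the claim.

The set where the holomorphic section $t$ does not vanish is dense, so $\det\rho=0$ on
all of $M$. Denote by $\omega$ and $\hat\rho$ the real $(1,1)$-forms corresponding to
the metric and to $\rho$. Both are closed, and $\hat\rho^{\,n}=0$. Since $M$ is
biholomorphic to $\CP^n$, we have $[\hat\rho]=c[\omega]$ in cohomology for some real
$c$. Then
$$
c^n\int_M\omega^n=\int_M\hat\rho^{\,n}=0 .
$$
Thus $c=0$ and $\int\hat\rho\wedge\omega^{n-1}=0$, which for $\rho\ge0$ means that
$\rho=0$.

For any unitary frame, $\rho(X,\bar X)$ is the sum of the non-negative numbers
$R'(X,\bar X,e_k,\bar e_k)$. Hence $R'(X,\bar X,Y,\bar Y)=0$ for all $X,Y$. So $M$ is a
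compact simply connected K\"ahler manifold of constant holomorphic sectional curvature
$4$, that is, the model space. We have proved our main result.

\begin{theorem}
Let $M$ be a compact connected K\"ahler manifold of complex dimension $n$ whose
bisectional curvature satisfies (\ref{bis}). Then
$$
\lambda_k(M)\ \ge\ \lambda_k(\CP^n)\qquad\mbox{for all } k\ge0 .
$$
If equality holds for some $k\ge1$, then $M$ is holomorphically isometric to $\CP^n$
with the Fubini--Study metric.
\end{theorem}

In particular, among these manifolds $\CP^n$ is the only maximiser of the heat trace
$\sum e^{-t\lambda_k}$, for each $t>0$. If the bisectional curvature lies between
$\kappa_1$ and $\kappa_2$ times that of $\CP^n$, with $\kappa_1>0$, then Theorems 2 and
3 give
$$
\kappa_1\,\lambda_k(\CP^n)\le\lambda_k(M)\le\kappa_2\,\lambda_k(\CP^n)
\qquad\mbox{for all } k .
$$

{\bf Example 2. Product of two spheres.}

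The condition (\ref{bis}) cannot be replaced by its trace
$R_{i\bar j}\ge(n+1)\delta_{ij}$. Take $M=\CP^1\times\CP^1$ with the product Einstein
metric for which $R_{i\bar j}=3\delta_{ij}$, as for $\CP^2$. Each factor has the
eigenvalues $6l(l+1)$ with multiplicities $2l+1$. The positive spectrum of $M$ therefore
begins with $12$ (six times) and $24$ (nine times), and
$$
\lambda_9(M)=24<32=\lambda_9(\CP^2).
$$

\section{Circle bundles and comparison with the round sphere}

Suppose that the magnetic field of $\xi$ is constant: $B_{i\bar j}=w\delta_{ij}$ with
$w>0$. Let $S\to M$ be the unit circle bundle of $\xi$, and let $\eta$ be its connection
form, with period $2\pi$ along the fibres. The metric
$$
ds_S^2=w^{-2}\eta^2+ds^2
$$
makes $S$ a {\it regular Sasakian manifold} of dimension $2n+1$. Every compact connected
regular Sasakian manifold arises in this way (see \cite{BG}). The Fubini--Study metric
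with $\xi={\cal O}(1)$ and $w=1$ gives the unit sphere $S^{2n+1}$.

If the sectional curvature of $S$ is at least $1$, then $M$ satisfies (\ref{bis}).
Indeed, let $u,v$ be orthonormal real tangent vectors of $M$, and let $J$ be the complex
structure. O'Neill's formula for their horizontal lifts gives
$$
K_M(u,v)=K_S(u,v)+3\la Ju,v\ra^2\ \ge\ 1+3\la Ju,v\ra^2 .
$$
The right-hand side is the sectional curvature of $R^0$. So the K\"ahler curvature
tensor $R-R^0$ has non-negative sectional curvature. By the Bianchi identity its
bisectional curvature is a sum of two sectional curvatures with non-negative
coefficients, and is non-negative as well.

From now on we assume only (\ref{bis}). Then $M$ is biholomorphic to $\CP^n$ and
$\xi={\cal O}(p)$ with $p\ge1$. The Ricci form is the curvature of ${\cal O}(n+1)$, so
it is cohomologous to $(n+1)\frac wp\,\omega$. It is also at least $(n+1)\omega$. Hence
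$w\ge p$.

Expand the functions on $S$ in Fourier series along the fibres. The modes $j$ and $-j$
have the same spectrum, by complex conjugation. For $j\ge0$ one of them consists of the
sections of $\xi^j$, on which $-\Delta_S$ acts as $H+w^2j^2$. By (\ref{H}) this operator
is
$$
4L_0+2nwj+w^2j^2 .
$$
Apply Theorem 2 to $\xi^j={\cal O}(pj)$ with $\kappa=1$ and $\beta=wj$. The eigenvalues
in this mode are bounded below, term by term, by the sequence in which the number
$$
4m(m+n+wj)+2nwj+w^2j^2=(2m+wj)(2m+wj+2n)
$$
is repeated $d(m,pj)$ times, $m=0,1,2,\dots$ Since $w\ge p$, the bound remains true with
$wj$ replaced by $pj$.

For the unit sphere, Example 1 shows that the whole spectrum consists of the numbers
$$
(2m+|q|)(2m+|q|+2n),\qquad m\ge0,\quad q\in\mathbf{Z},
$$
with multiplicities $d(m,|q|)$. The lower bounds just found form the part of this list
with $q$ divisible by $p$. Hence the eigenvalue counting function of $S$ nowhere exceeds
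that of the sphere, and we arrive at

\begin{theorem}
Let $S$ be a compact connected regular Sasakian manifold of dimension $2n+1$ whose base
satisfies (\ref{bis}). This is the case, in particular, if the sectional curvature of
$S$ is at least $1$. Then
$$
\lambda_k(S)\ \ge\ \lambda_k(S^{2n+1})\qquad\mbox{for all } k\ge0 .
$$
\end{theorem}

{\bf Remark.} Consider the cone $dr^2+r^2ds_S^2$ and any real $d\ge0$. By separation of
variables, the harmonic functions on it which are bounded near the vertex and grow at
most like $r^d$ form a space of dimension $\#\{k:\lambda_k(S)\le d(d+2n)\}$. By Theorem
5 this is at most the corresponding dimension for $\mathbf{R}^{2n+2}$. So the sharp
bound in Yau's problem holds for these cones.

\end{document}
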